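# Leray's flux problem with Navier slip in all dimensions, and steady flows with sources on closed hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the steady Navier–Stokes equations are solvable in every smooth bounded three-dimensional domain, with arbitrary fluxes through the boundary components, for every sufficiently small positive slip length. No symmetry or smallness of the data is assumed, and the a priori bound is explicit. The result holds on compact Riemannian manifolds of any dimension, with arbitrary prescribed divergence, provided friction dominates curvature. This condition is sharp for a priori bounds, and existence can fail without it. We give an annulus with positive wall friction, and a closed convex surface without Killing fields, on which certain smooth data admit no steady solution.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d\ge2$. Its boundary is smooth and may be empty. Let $n$ be the outer normal and $S(X,Y)=\nabla_Xn\cdot Y$ the second fundamental form. Write $Du$ for the symmetric gradient and $u_\tau$ for the tangential part. We study

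$$
\begin{aligned}
-2\nu\operatorname{div}Du+\nabla_uu+\alpha u+\nabla p&=F,& \operatorname{div}u&=f&&\text{in }M,\\
2\nu(Du\,n)_\tau+\beta u_\tau&=b,& u\cdot n&=h&&\text{on }\partial M,
\end{aligned}\tag{1}
$$

under the necessary condition $\int_Mf=\int_{\partial M}h$. Here $\nu>0$, the bulk friction $\alpha$ is a bounded symmetric tensor field (for instance a scalar), and the wall friction $\beta$ is a Lipschitz function.

The energy method fails because
$$\int\nabla_uu\cdot u=\tfrac12\int_{\partial M}h|u|^2-\tfrac12\int f|u|^2$$
has no sign.

### Known results

*No-slip walls.* Leray [L] proved existence when the flux through each boundary component vanishes. Leray's problem asks whether zero total flux suffices. Korobkov, Pileckas and Russo [KPR] proved that it does in the planar and axisymmetric cases. Korobkov, Lyu and Weng [KLW] treated helical symmetry. Zhang [Z] extended [KPR] to Lipschitz domains and energy-class data. These proofs argue by contradiction and use a two-dimensional structure.

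*Navier slip.* Galdi and Yamamoto [GY] solved (1) in planar domains, with $f=\alpha=0$, when $\beta\ge\max(0,2\nu S)$ and $\beta\not\equiv0$. They assume $F\in H^1$, $h\in H^{3/2}$ and $b\in H^{1/2}$. They leave two problems open.

1. Their key ingredient fails in three dimensions. Their argument does not apply directly there, even if every flux vanishes.
2. They ask whether the planar problem is solvable for every $\beta\ge0$. An example of Korobkov and Ren, reported in [GY], shows that a priori bounds can fail, but it does not decide existence.

*Closed hypersurfaces.* Benavides, Nochetto and Shakipov [BNS] prove existence results for $d\le4$ with the Bochner Laplacian as viscous operator. Nochetto and Shakipov [NS] show that solving the pressure Poisson reformulation with general data amounts to solving the original problem with general $f$. They leave the stationary nonlinear problem open [NS, §5], noting that the energy bound is lost when $f\ne0$.

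### New results

We write $(\cdot,\cdot)$ for the $L^2$ product and $\|\cdot\|_r$ for the $L^r$ norm. Let
$$\mathcal V=\{v\in H^1:\operatorname{div}v=0,\ v\cdot n=0\},$$
and let $\mathcal V^\infty$ consist of its elements that are smooth up to the boundary. For compatible $f\in L^2$ and $h\in H^{1/2}$, put $a=\nabla\phi$, where $\Delta\phi=f$ and $\partial_n\phi=h$. Then $\|a\|_{H^1}\le C(\|f\|_2+\|h\|_{H^{1/2}})$.

Let $\ell(v)=\int F\cdot v+\int_{\partial M}b\cdot v$, or more generally let $\ell\in\mathcal V'$. A *weak solution* is a field $u\in a+\mathcal V$ such that

$$2\nu(Du,Dv)+\int(\nabla_uu+\alpha u)\cdot v+\int_{\partial M}\beta u_\tau\cdot v=\ell(v)\qquad\forall v\in\mathcal V^\infty.\tag{2}$$

Our hypotheses do not involve the data.

- **(H1)** $\alpha\ge2\nu\operatorname{Ric}$ in $M$ and $\beta\ge2\nu S$ on $\partial M$, as quadratic forms.
- **(H2)** The linear Stokes problem, namely (2) without $\nabla_uu$, has only the zero solution for zero data.

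Under (H1), condition (H2) is automatic in a Euclidean domain with $\alpha,\beta\ge0$, and on any $M$ with first Betti number zero (see §2).

**Theorem 1.** *Assume (H1) and (H2). Let $f\in L^2$ and $h\in H^{1/2}$ satisfy $\int_M f=\int_{\partial M}h$.*

*(a) If $d\in\{2,3\}$, then for every $\ell\in\mathcal V'$ there is a weak solution with*
$$\|u\|_{H^1}\le Ce^{C\|a\|_{H^1}}\big(1+\|\ell\|_{\mathcal V'}^2\big).$$

*(b) Let $d\ge2$ be arbitrary. Suppose that $F\in L^2$, $b\in H^{1/2}$, $h\in H^{3/2}$, and $a\in L^q$ for some $q\in(d,\infty)$. Then there is a weak solution with*
$$\|u\|_{H^1}\le Ce^{C\|a\|_q}\big(\|f\|_2+\|h\|_{H^{3/2}}+\|F\|_2+\|b\|_{H^{1/2}}\big).$$

*The constants depend only on $M,\nu,\alpha,\beta,q$. Every smooth solution obeys the same bounds.*

Taking $\alpha=0$, $f=0$, $\beta=\nu/\varepsilon$ and $b=\beta(u_*)_\tau$ solves the three-dimensional flux problem with slip length $\varepsilon$.

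**Corollary.** *Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain, let $\kappa$ be the largest principal curvature of $\partial\Omega$, and let $0<\varepsilon\le1/(2\kappa)$. For every $\nu>0$, $F\in L^{6/5}$ and $u_*\in H^{1/2}(\partial\Omega)$ with $\int_{\partial\Omega}u_*\cdot n=0$, the problem*
$$-\nu\Delta u+u\cdot\nabla u+\nabla p=F,\qquad\operatorname{div}u=0\quad\text{in }\Omega,$$
$$u+2\varepsilon(Du\,n)_\tau=u_*\quad\text{on }\partial\Omega$$
*has a weak solution in $H^1(\Omega)$.*

Our bound is not uniform as $\varepsilon\to0$. **We do not solve the three-dimensional no-slip problem.**

On a closed hypersurface, Theorem 1 gives existence for arbitrarily large $f$ whenever the constant friction satisfies $\alpha\ge2\nu\operatorname{Ric}$. The choice $\alpha=2\nu\operatorname{Ric}$ also covers the frictionless model with the Hodge Laplacian when the first Betti number vanishes.

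The next two theorems show what happens without (H1). In both, $\nu=1$ and the Stokes operator is coercive.

**Theorem 2.** *Let $M=\{x\in\mathbb R^2:R\le|x|\le1\}$ with $0<R<1$, and let $\alpha$, $f$, $F$ vanish. Let $\beta$ be constant, so that (H1) reads $\beta\ge2$. For each $\beta\in(0,2)$ there is $\mu>0$ such that, with $h=-\mu\,x\cdot n/|x|^2$:*

*(a) For $b=0$, problem (1) has a full line of smooth solutions.*

*(b) If $\beta$ is sufficiently small, $b=\beta e_\varphi$ on the outer circle and $b=0$ on the inner circle, then (1) has no weak solution.*

Part (b) describes an outer wall rotating at unit speed, with radial inflow. It answers the question of Galdi and Yamamoto negatively. Neustupa [Ne] found unsolvable data for prescribed boundary vorticity, but there the linear operator already has a kernel.

**Theorem 3.** *(a) On the unit sphere $S^2$, (H1) reads $\alpha\ge2$. For each constant $\alpha\in(0,2)$ there is a smooth $f$ for which (1), with $F=0$, has a full line of smooth solutions.*

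*(b) There are a smooth, closed, strictly convex surface in $\mathbb R^3$ without nonzero Killing fields, and smooth data $F,f$ with $\int f=0$, for which (1) with $\alpha=0$ has no weak solution.*

Thus the stationary problem of [NS, §5] is not solvable in general.

### The idea

Take $\nu=1$. Written for the head pressure $\Phi=p+\frac12|u|^2-2f$, the pressure Poisson equation of [NS] becomes
$$\Delta\Phi-u\cdot\nabla\Phi=|du|^2+\operatorname{div}G-u\cdot G,\qquad G=F-(\alpha-2\operatorname{Ric})u .$$
We test this equation with the positive invariant density $\rho$ of $\Delta-u\cdot\nabla$. Equivalently, we test (2) with the solenoidal field $\rho u+\nabla\rho$. The cubic terms cancel pointwise, and $\max\rho/\min\rho$ is bounded in terms of $f$ and $h$ alone. We then use this test field as the unknown in a Galerkin scheme.

Duality arguments for the head pressure were used by Frehse and Růžička [FR] in regularity theory. The scalar estimates below use the truncation methods of Stampacchia and Trudinger [GT, Ch. 8].

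## 2. The curl form of the equations

Rescaling the velocity, the coefficients and the data reduces us to $\nu=1$. We identify vector fields with 1-forms, so that $du(X,Y)=\nabla_Xu\cdot Y-\nabla_Yu\cdot X$. On 2-forms we use $\langle\omega,\omega'\rangle=\frac12\omega_{ij}\omega'^{ij}$. In $\mathbb R^3$ this gives $|du|=|\operatorname{curl}u|$.

Let $Q$ be the $L^2$-orthogonal projection onto gradients. By elliptic regularity for the Neumann problem, $Q$ is bounded on $W^{k,r}$ for all $k\ge0$ and $1<r<\infty$. Its kernel in $H^1$ is $\mathcal V$. In particular, $\mathcal V^\infty$ is dense in $\mathcal V$.

For a function $g$ and a tangential field $X$ on $\partial M$, we have
$$|\langle\nabla_\tau g,X\rangle|\le C\|g\|_{H^{1/2}}\|X\|_{H^{1/2}}.\tag{3}$$

For $u\in H^1$ and $v\in\mathcal V$, the following Bochner identity holds:
$$2(Du,Dv)=(du,dv)-2\int\operatorname{Ric}(u,v)-2\int_{\partial M}S(u_\tau,v)+2\langle\nabla_\tau(u\cdot n),v\rangle.\tag{4}$$
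By density it suffices to check it for smooth fields. We have $2Du:Dv=\langle du,dv\rangle+2\nabla_iu^j\nabla_jv^i$, and
$$\int\nabla_iu^j\nabla_jv^i=\int_{\partial M}n\cdot\nabla_vu-\int v\cdot\nabla\operatorname{div}u-\int\operatorname{Ric}(u,v).$$
The middle term vanishes because $v\in\mathcal V$. On the boundary, $n\cdot\nabla_vu=v\cdot\nabla_\tau(u\cdot n)-S(u_\tau,v)$. This proves (4).

Put $A=\alpha-2\operatorname{Ric}$ and $B=\beta-2S$, and define
$$E(u,v)=(du,dv)+\int Au\cdot v+\int_{\partial M}Bu_\tau\cdot v_\tau,$$
$$N(u,v)=E(u,v)+\int du(u,v),\qquad\tilde\ell(v)=\ell(v)-2\langle\nabla_\tau h,v\rangle .$$
Since $\nabla_uu\cdot v=du(u,v)+v\cdot\nabla\frac12|u|^2$, problem (2) is equivalent to
$$u\in a+\mathcal V,\qquad N(u,v)=\tilde\ell(v)\quad\forall v\in\mathcal V^\infty.\tag{5}$$

Identity (4), the formula $|\nabla w|^2=|Dw|^2+\frac12|dw|^2$ and the trace inequality give Gaffney's inequality
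$$\|w\|_{H^1}\le C(\|dw\|_2+\|w\|_2),\qquad w\in\mathcal V.\tag{6}$$

Under (H1), $E$ is a nonnegative symmetric form on $H^1$. By (4), it agrees on $\mathcal V$ with the Stokes form. Hence (H2) says that $E(w,w)>0$ for $0\ne w\in\mathcal V$. By (6) and Rellich's theorem, $E(w,w)\ge c\|w\|_{H^1}^2$ on $\mathcal V$. Since $E(u,u)\ge\frac12E(u-a,u-a)-E(a,a)$, every $a\in H^1$ satisfies
$$E(u,u)\ge c\|u\|_{H^1}^2-C\|a\|_{H^1}^2\qquad\text{for all }u\in a+\mathcal V.\tag{7}$$

We can now justify the remark on (H2). If $w\in\mathcal V$ and $E(w,w)=0$, then $dw=0$. When the first Betti number vanishes, $w$ is a gradient, so $w=0$. When $\alpha,\beta\ge0$, we also have $Dw=0$, so $w$ is parallel. In a bounded Euclidean domain, tangency to the boundary then forces $w=0$.

## 3. Proof of Theorem 1

We parametrize the smooth fields in $a+\mathcal V$ nonlinearly, as
$$u=e^{-\theta}V-\nabla\theta,\qquad V\in\mathcal V^\infty.\tag{8}$$
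The constraint $u-a\in\mathcal V$ is equivalent to the scalar equation
$$\nabla\theta=Q(e^{-\theta}V-a).\tag{9}$$
In case (a) we set $q=6$, so that $\|a\|_q\le C\|a\|_{H^1}$. In the next three lemmas, $a$ is any smooth vector field.

**Lemma 1.** *If $V\in\mathcal V$ and $\theta\in H^1\cap L^\infty$ satisfy (9), then*
$$\|\nabla\theta\|_2\le\|a\|_2,\qquad\operatorname{osc}\theta\le\Theta:=C_0\|a\|_q,$$
*where $C_0$ depends only on $M$ and $q$.*

*Proof.* Pair (9) with $\nabla(\theta-k)_+$, where $k\in\mathbb R$. The term containing $V$ vanishes, because $e^{-\theta}\nabla(\theta-k)_+=-\nabla e^{-\max(\theta,k)}$ is a gradient. Thus
$$\|\nabla(\theta-k)_+\|_2\le\|a\|_{L^2(\{\theta>k\})}.$$
Taking $k<\inf\theta$ proves the first bound.

Set $\lambda(k)=|\{\theta>k\}|$, $y(k)=\int(\theta-k)_+$ and $\gamma=\frac1d-\frac1q>0$. Hölder's inequality gives $\|\nabla(\theta-k)_+\|_1\le\|a\|_q\lambda(k)^{1-1/q}$.

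Let $k_0$ be a median of $\theta$. For $k\ge k_0$, the function $(\theta-k)_+$ vanishes on at least half of $M$. The Sobolev–Poincaré inequality in $W^{1,1}$ therefore gives
$$y(k)\le\lambda(k)^{1/d}\|(\theta-k)_+\|_{d/(d-1)}\le C\|a\|_q\lambda(k)^{1+\gamma}.$$
We may assume $a\ne0$. Since $y'=-\lambda$ almost everywhere, we obtain
$$-\big(y^{\gamma/(1+\gamma)}\big)'\ge c\|a\|_q^{-1/(1+\gamma)}$$
as long as $y>0$. Also $y(k_0)\le C\|a\|_q$. Hence $y$ vanishes at $k_0+C\|a\|_q$, which bounds $\theta-k_0$ from above. The same argument with $(k-\theta)_+$ bounds it from below. ∎

**Lemma 2.** *For each $V\in\mathcal V^\infty$, equation (9) has a unique smooth solution with $\int\theta=0$. On each finite-dimensional subspace of $\mathcal V^\infty$, the map $V\mapsto\theta\in C^\infty(M)$ is continuous.*

*Proof.* For $\theta\in C^0(M)$, let $T\theta$ be the mean-zero function with $\nabla T\theta=Q(e^{-\theta}V-a)$. The embedding $W^{1,q}\subset C^0$ is compact, so $T$ is continuous and compact on $C^0$.

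If $\theta=sT\theta$ with $0\le s\le1$, then $\theta$ solves (9) with $(sV,sa)$ in place of $(V,a)$. Lemma 1 gives $\|\theta\|_\infty\le\Theta$. The Leray–Schauder theorem yields a fixed point. Bootstrapping in (9) shows that it is smooth, with each Sobolev norm bounded in terms of norms of $V$ and $a$.

The difference $\zeta$ of two mean-zero solutions satisfies $\nabla\zeta=Q(\zeta X)$ for a bounded field $X$. Pairing with $\nabla\big(\zeta_+/(\delta+\zeta_+)\big)$, where $\delta>0$, gives
$$\int\frac{|\nabla\zeta_+|^2}{(\delta+\zeta_+)^2}\le\int|X|\frac{|\nabla\zeta_+|}{\delta+\zeta_+}.$$
Hence $\|\nabla\log(1+\zeta_+/\delta)\|_2\le\|X\|_2$. Since $\int\zeta=0$, the function $\zeta_+$ vanishes on a set of positive measure. By Poincaré's inequality, $\log(1+\zeta_+/\delta)$ stays bounded in $L^2$ as $\delta\to0$. Thus $\zeta_+=0$, and so $\zeta=0$.

Continuity follows from the Sobolev bounds, compactness and uniqueness. ∎

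**Lemma 3.** *Let $V\in\mathcal V^\infty$, let $\theta$ be a smooth solution of (9), and define $u$ by (8). If $N(u,V)\le\tilde\ell(V)$, then $\|u\|_{H^1}\le\mathcal R(a)$, where*
$$\mathcal R(a)=\begin{cases}Ce^{C\|a\|_{H^1}}\big(1+\|\tilde\ell\|^2_{\mathcal V'}\big)&\text{in case (a)},\\[2pt] Ce^{C\|a\|_q}\big(\|a\|_{H^1}+\Lambda\big)&\text{in case (b)},\end{cases}$$
*and $\Lambda=\|F\|_2+\|b\|_{H^{1/2}}+\|h\|_{H^{3/2}}$.*

*Proof.* Put $\rho=e^{\theta-\max\theta}$ and $U=\|u\|_{H^1}$. Lemma 1 gives
$$e^{-\Theta}\le\rho\le1,\qquad\|\nabla\rho\|_2\le\|a\|_2.$$
The field
$$W=\rho u+\nabla\rho=e^{-\max\theta}V$$
belongs to $\mathcal V^\infty$ and satisfies $N(u,W)\le\tilde\ell(W)$.

We have $dW=\rho\,du+d\rho\wedge u$ and $\langle du,d\rho\wedge u\rangle=du(\nabla\rho,u)$. By antisymmetry, $du(u,W)=du(u,\nabla\rho)=-du(\nabla\rho,u)$. Adding these gives the key pointwise identity
$$\boxed{\ \langle du,dW\rangle+du(u,W)=\rho\,|du|^2.\ }$$
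Consequently,
$$N(u,W)=\int\rho\big(|du|^2+Au\cdot u\big)+\int_{\partial M}\rho\,Bu_\tau\cdot u_\tau+\int Au\cdot\nabla\rho+\int_{\partial M}Bu_\tau\cdot\nabla_\tau\rho .$$
By (H1), the first two integrals sum to at least $e^{-\Theta}E(u,u)$. The last two are bounded by $C\|a\|_2U$. For the boundary term, apply (3) to $\rho$ minus its mean over $M$. Using (7), we get
$$ce^{-\Theta}U^2\le C\|a\|_{H^1}^2+C\|a\|_2U+|\tilde\ell(W)|.\tag{10}$$

In case (b), $\tilde\ell(W)=\int F\cdot W+\int_{\partial M}(b-2\nabla_\tau h)\cdot W$. By (3), this is at most $C\Lambda(U+\|a\|_2)$ in absolute value. Then (10) gives the claim.

In case (a), $QW=0$ gives $\nabla\rho=-Q(\rho u)$ and $W=(I-Q)(\rho u)$. Thus $\|W\|_2\le U$ and $\|\nabla\rho\|_6\le C\|u\|_6\le CU$. By interpolation, $\|\nabla\rho\|_3\le C\|a\|_2^{1/2}U^{1/2}$. Now (6) yields
$$\|W\|_{H^1}\le C\big(U+\|\nabla\rho\|_3\|u\|_6\big)\le C\big(U+\|a\|_2^{1/2}U^{3/2}\big).$$
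Inserting this in (10) gives
$$U\le Ce^{2\Theta}\big(\|a\|_{H^1}+\|\tilde\ell\|_{\mathcal V'}+\|a\|_2\|\tilde\ell\|_{\mathcal V'}^2\big),$$
which implies the claim. ∎

*Proof of Theorem 1.* Choose smooth fields $a_k\to a$ in $H^1\cap L^q$, and keep $\tilde\ell$ fixed. Choose increasing finite-dimensional spaces $X_k\subset\mathcal V^\infty$ whose union is dense in $\mathcal V^\infty$ for the $C^1$ norm.

For $V\in X_k$, let $u_k(V)\in a_k+\mathcal V$ be given by (8) and Lemma 2, with $a_k$ in place of $a$. Define a continuous map $P_k:X_k\to X_k$ by
$$(P_kV,v)=N(u_k(V),v)-\tilde\ell(v),\qquad v\in X_k.$$
By (8) and Lemma 1,
$$\|V\|_2\le e^{C_0\|a_k\|_q}\big(\|u_k(V)\|_2+\|a_k\|_2\big).$$
So $\|u_k(V)\|_{H^1}>\mathcal R(a_k)$ on a large sphere in $X_k$. Lemma 3 then gives $(P_kV,V)>0$ on that sphere. By Brouwer's theorem, $P_k$ has a zero $V_k$. A second application of Lemma 3 shows that $u_k=u_k(V_k)$ satisfies $\|u_k\|_{H^1}\le\mathcal R(a_k)$.

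A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $u\in a+\mathcal V$, with $\|u\|_{H^1}\le\mathcal R(a)$. For smooth $v$, these convergences imply $N(u_k,v)\to N(u,v)$ in every dimension. Thus (5) holds for $v\in\bigcup_kX_k$, and by density for all $v\in\mathcal V^\infty$. The stated bounds follow, using $\|\tilde\ell\|_{\mathcal V'}\le\|\ell\|_{\mathcal V'}+C\|a\|_{H^1}$ in case (a).

Finally, let $u$ be any smooth solution. The Neumann problem for $\Delta-u\cdot\nabla$ has principal eigenvalue $0$, with eigenfunction $1$. By the Krein–Rutman theorem, the adjoint problem
$$\operatorname{div}(\rho u+\nabla\rho)=0,\qquad(\rho u+\nabla\rho)\cdot n=0$$
has a smooth solution $\rho>0$. Lemma 3 applies with $\theta=\log\rho$ and $V=\rho u+\nabla\rho$. ∎

## 4. The annulus: proof of Theorem 2

Use polar coordinates $(r,\varphi)$. Here $a=-(\mu/r)e_r$. Let $\omega$ be the scalar vorticity of $u$. Since $u_r$ is constant on each boundary circle, the Navier condition reads
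$$\pm(\omega-2u_\varphi/r)+\beta u_\varphi=b_\varphi,\tag{11}$$
with the plus sign at $r=1$ and the minus sign at $r=R$.

**Step 1: rotationally symmetric solutions.** These have the form $u=a+(\Gamma(r)/r)e_\varphi$, with $\omega=\Gamma'/r$. The radial momentum equation determines the pressure. The angular equation is $\omega'=-\mu\omega/r$, so $\omega=cr^{-\mu}$. The inner boundary condition then gives $\Gamma(1)=cG(\mu)$, where
$$G(\mu)=\frac{R^{2-\mu}}{2+\beta R}+\int_R^1r^{1-\mu}\,dr .$$
The outer boundary condition becomes
$$c\,\big[1-(2-\beta)G(\mu)\big]=b_\varphi(1).\tag{12}$$

The function $G$ increases strictly to infinity, and $G(0)<\frac12$. Hence the bracket vanishes for exactly one $\mu=\mu(\beta)>0$. With this choice, (12) proves (a). It also shows that the data in (b) admit no symmetric solution.

For $\beta=0$ we have $G(0)=\frac12$, so $\mu(\beta)\to0$ as $\beta\to0$. It remains to show that every weak solution in (b) is symmetric when $\epsilon=\beta+\mu$ is small. Below, constants depend only on $R$.

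**Step 2: separating the rigid rotation.** Weak solutions belong to $H^2$ by the regularity theorem in [GY]. Let $K=re_\varphi$, and write
$$u=a+tK+v,\qquad t\in\mathbb R,\quad v\in\mathcal V,\quad(v,K)=0.$$
Set $\zeta=\operatorname{curl}v=\omega-2t$ and $\sigma=\epsilon(1+|t|)$. Let $\dot v\in\mathcal V$ be obtained by applying $\partial_\varphi$ to the polar components of $v$. Write $y\wedge z=y_rz_\varphi-y_\varphi z_r$. Cartan's formula gives
$$\zeta\,K\wedge z=\big(\dot v-\nabla(K\cdot v)\big)\cdot z.\tag{13}$$

For $y,z\in\mathcal V$ we have $\int y\wedge z=0$, because $y$ has a single-valued stream function. Also $(Da,Dz)=0$, because $\operatorname{div}Da=0$ and $Da\,n$ is normal. So (2) becomes, for all $z\in\mathcal V$,
$$2(Dv,Dz)+\beta\int_{\partial M}v\cdot z+t(\dot v,z)+\int\zeta\,(a+v)\wedge z=\ell_t(z),\tag{14}$$
where
$$\ell_t(z)=\int_{\partial M}(b-t\beta K)\cdot z-2t\int a\wedge z .$$
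The functional $\ell_t$ is rotation invariant and has norm at most $C\sigma$.

Korn's inequality $\|z\|_{H^1}\le C\|Dz\|_2$ holds for $z\in\mathcal V$ orthogonal to $K$. Taking $z=v$ in (14) and absorbing the term containing $a$ gives $\|v\|_{H^1}\le C\sigma$.

Next, $\Delta\zeta=u\cdot\nabla\zeta$, and (11) gives $|\zeta|\le C(|v|+\sigma)$ on $\partial M$. The maximum principle and the div–curl estimate in $W^{1,4}$ give
$$\|\zeta\|_\infty\le C(\|v\|_\infty+\sigma),$$
$$\|v\|_\infty\le C(\|\zeta\|_4+\|v\|_2)\le C\big(\sigma^{1/2}\|\zeta\|_\infty^{1/2}+\sigma\big).$$
Therefore
$$\|\zeta\|_\infty+\|v\|_\infty\le C\sigma.\tag{15}$$

**Step 3: symmetry.** Write $v=\bar v+\tilde v$ and $\zeta=\bar\zeta+\tilde\zeta$, where a bar denotes the average over rotations. Then $\bar v=g(r)K$ and $\bar\zeta=2g+rg'$. So (15) gives $|g|+|g'|\le C\sigma$. Put $X=\|\dot v\|_2$ and $Z=\|\tilde v\|_{H^1}$. We have $\|\tilde v\|_2\le X\le CZ$.

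Let $z\in\mathcal V$ satisfy $\bar z=0$. Then $\ell_t(z)=0$. Applying (13) to $\tilde v$ and integrating by parts, we get
$$\int\zeta\,\bar v\wedge z=\int g\tilde\zeta\,K\wedge z=\int g\,\dot v\cdot z+\int(K\cdot\tilde v)\,\nabla g\cdot z .$$
This is bounded by $C\sigma X\|z\|_2$. By (15), so is $\int\zeta\,\tilde v\wedge z$. Moreover, $\int\zeta\,a\wedge z=\int\tilde\zeta\,a\wedge z$. Thus (14) implies
$$\Big|2(D\tilde v,Dz)+\beta\int_{\partial M}\tilde v\cdot z+t(\dot v,z)\Big|\le C(\sigma X+\epsilon Z)\|z\|_2.$$

For $z=\tilde v$, the third term vanishes, and Korn's inequality gives $Z^2\le C\sigma X^2$. For $z=\dot v$, the first two terms vanish by rotation invariance. This gives
$$|t|X^2\le C(\sigma+\epsilon\sqrt\sigma)X^2.$$

Suppose that $X\ne0$. The first estimate and $X\le CZ$ give $1\le C\sigma$. The second then gives $|t|\le C\sigma$. Hence $1+|t|\le C\epsilon(1+|t|)$, which is false for small $\epsilon$. So $X=0$ and $u$ is symmetric, contradicting (12). ∎

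## 5. Closed surfaces: proof of Theorem 3

Consider a metric $g$ on $S^2$, with Gauss curvature $\kappa_g$. Let $J$ be rotation by $\pi/2$. On 1-forms, $J$ is the conformally invariant Hodge star. Every solenoidal field has the form $w=J\nabla\psi$. Its vorticity is $\omega=\Delta\psi$, and its Hodge Laplacian is $Hw=-J\nabla\omega$.

In this section, $a$ denotes any smooth field with $\operatorname{div}a=f$. Substituting $u=a+w$ in (1) gives, modulo gradients,
$$Lw+\alpha w+dw(w,\cdot)=F-\big(-2\operatorname{div}Da+\nabla_aa+\alpha a\big),\tag{16}$$
where
$$Lw=(H-2\kappa_g)w+\omega Ja+da(w,\cdot).$$
We shall also use
$$\int dw(w,J\nabla\chi)=\int\omega\,d\psi\wedge d\chi.\tag{17}$$

### Part (a)

Put $\gamma=2-\alpha$ and $c=4/\gamma-2>0$. Take $\psi=-x_3/\gamma-cx_3^3/12$, so that $\omega=x_3+cx_3^3$. Define the smooth gradient field
$$a=\frac{\nabla\omega+\gamma\nabla\psi}{\omega}=\frac{c\,(3-\gamma/4)\,x_3}{1+cx_3^2}\,\nabla x_3 .$$
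Then $Lw+\alpha w=J(-\nabla\omega-\gamma\nabla\psi+\omega a)=0$. The term $dw(w,\cdot)=-\omega\nabla\psi$ is a gradient. So is the right side of (16) when $F=0$. Hence $a+tw$ solves (1) with $f=\operatorname{div}a$ for every $t\in\mathbb R$. ∎

### Part (b)

We perturb the round metric $g_0$ so that its three rotations obey a forced Euler-top system that has no equilibrium. Let $\epsilon>0$ be small and put $\eta=\epsilon^2$. In Steps 1 and 2, each $O(\cdot)$ holds in every $C^k$ norm.

**Step 1: the surface.** Let $Y=x_1^2-x_2^2$. Fix a smooth odd function $\vartheta\not\equiv0$ that is nonnegative on $(0,\infty)$ and supported in $\frac15<|s|<\frac13$. Set
$$\chi=\vartheta(x_3)Y,\qquad\psi_3=x_3+\eta\chi,\qquad m=-\frac{\Delta_0\psi_3}{2\psi_3},\qquad g=mg_0 .$$
Outside the bands $\mathcal B=\{\frac15\le|x_3|\le\frac13\}$ we have $m=1$. By construction, $-\Delta_g\psi_3=2\psi_3$.

The factor $m$ is even in each coordinate, and
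$$m=1+\eta m_1+O(\eta^2),\qquad m_1=-\frac{(\Delta_0+2)\chi}{2x_3}.$$
The function $Y/x_3$ is homogeneous of degree one. Hence $(\Delta_0+2)(Y/x_3)=\Delta_{\mathbb R^3}(Y/x_3)=2Y/x_3^3$ on $\mathcal B$. Since $m_1$ is a function of $x_3$ times $Y$, it follows that
$$\int m_1x_1^2=-\int m_1x_2^2=\frac12\int m_1Y=-\frac12\int\frac{\chi Y}{x_3^3}<0 .$$

Among functions odd in $x_i$ and even in the other coordinates, $2$ is a simple eigenvalue of $-\Delta_0$. First-order perturbation theory for $-\Delta_0\psi=\lambda m\psi$ therefore gives eigenfunctions $\psi_i=x_i+O(\eta)$ of $-\Delta_g$, with eigenvalues
$$\lambda_1=2+c_0\eta+O(\eta^2),\qquad\lambda_2=2-c_0\eta+O(\eta^2),\qquad\lambda_3=2,\tag{18}$$
where $c_0>0$. By the min–max principle, all other nonzero eigenvalues exceed $5$.

A Killing field is skew-adjoint on functions and commutes with $\Delta_g$. It therefore annihilates the simple eigenfunctions $\psi_1,\psi_2,\psi_3$. Their differentials span every cotangent plane, so the field is zero. Since $\kappa_g=1+O(\eta)>0$, the solution of Weyl's problem [Ni] realizes $g$ as a smooth strictly convex surface in $\mathbb R^3$.

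Put $e_i=J\nabla\psi_i$. Then $e_i=K_i+O(\eta)$, where the $K_i$ are the rotation fields of the round sphere. In particular, $De_i=O(\eta)$.

**Step 2: the data.** We construct $a=O(\epsilon)$ such that $Le_3$ is a gradient. Regard $a$ as a 1-form, and write $\mathcal L$ for the Lie derivative. By Cartan's formula,
$$Le_3=2(1-\kappa_g)e_3+Ta-d\big(a(e_3)\big),\qquad Ta:=\mathcal L_{e_3}a-2\psi_3Ja .$$
Let $T_0$ be the operator $T$ for $\eta=0$.

On the round sphere, take $a_1=d\phi_1+Jd\phi_2$, with $\phi_1=c_1Y$ and $\phi_2=c_2x_1x_2x_3$. Then
$$\operatorname{curl}(T_0a_1)=K_3(\Delta_0+2)\phi_2-2\operatorname{div}(x_3\nabla\phi_1)=(\pm10c_2+16c_1)\,x_3Y,$$
where the sign depends on the orientation. Choose $c_1$ so that $f_1=\Delta_0\phi_1$ satisfies
$$\Big(\int f_1x_ix_j\Big)_{ij}=\operatorname{diag}(1,-1,0).$$
Then choose $c_2$ so that $T_0a_1$ is closed, hence exact.

Next we solve
$$Ta_2=-2(1-\kappa_g)e_3-\epsilon(T-T_0)a_1.\tag{19}$$
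The right side is $O(\eta)$ and supported in $\mathcal B$. On $\{\frac16\le|x_3|\le\frac25\}$, the orbits of $e_3$ are the closed level curves of $\psi_3$, and $\mathcal B$ is a union of orbits. Along each orbit, (19) is a periodic linear $2\times2$ system of ODEs.

For $\eta=0$, its monodromy is rotation by $\pm4\pi x_3$, which does not have the eigenvalue $1$ in this region. The same holds uniformly for small $\eta$. Thus there is a unique periodic solution on each orbit. It depends smoothly on the orbit, vanishes outside $\mathcal B$, and is $O(\eta)$. Extend it by zero.

Set $a=\epsilon a_1+a_2$ and $f=\operatorname{div}_ga=\epsilon f_1+O(\eta)$. Then $Le_3=\epsilon T_0a_1-d(a(e_3))$ is a gradient.

Modulo gradients, $Lw=-2\operatorname{div}Dw+\nabla_aw+\nabla_wa$. Integration by parts therefore gives
$$(Le_j,e_i)=2(De_j,De_i)-\int f\,e_i\cdot e_j-2\int De_i(a,e_j).$$
Since $K_i\cdot K_j=\delta_{ij}-x_ix_j$ and $\int f_1=0$, we obtain
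$$\big((Le_j,e_i)\big)_{ij}=\epsilon\operatorname{diag}(1,-1,0)+O(\epsilon^2).\tag{20}$$

Finally, fix $\delta\in(0,1]$ and set
$$F=-2\operatorname{div}Da+\nabla_aa+\delta e_3 .$$

**Step 3: reduction to three modes.** Suppose that $u=a+w$ is a weak solution. It is smooth by elliptic regularity. Write
$$w=\xi_1e_1+\xi_2e_2+\xi_3e_3+v,\qquad(v,e_i)=0,$$
and put $y=w-\xi_3e_3$ and $s=(\xi_1^2+\xi_2^2)^{1/2}$. Below, constants are independent of $\epsilon$, $\delta$ and $w$. By (16), every solenoidal $z$ satisfies
$$(Ly,z)+\int dw(w,z)=\delta\,(e_3,z).\tag{21}$$

We use the energy–enstrophy test field familiar from Arnold's stability method:
$$z=(H-2)w=(H-2)y=-J\nabla(\omega+2\psi).$$
The nonlinear term vanishes by (17), and $(e_3,z)=0$. Hence $(Ly,z)=0$. The definition of $L$ gives $\|Ly-z\|_2\le C\epsilon\|y\|_{H^1}$. Therefore
$$\|z\|_2\le C\epsilon\big(s+\|v\|_{H^1}\big).$$
The spectral gap gives $\|v\|_{H^1}\le C\|z\|_2$. Absorbing, we find
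$$\|v\|_{H^1}+\|Ly\|_2\le C\epsilon s.\tag{22}$$
Since $((H-2)v,e_i)=0$, estimates (20) and (22) give
$$\big((Ly,e_i)\big)_i=\epsilon\,(\xi_1,-\xi_2,0)+O(\epsilon^2s).\tag{23}$$

Next, $\int dw(w,e_i)=-\int De_i(w,w)$. Replacing $w$ by $w-v$ changes this quantity by $O(\eta\epsilon s|\xi|)$. The integral $\int\psi_j\,d\psi_k\wedge d\psi_i$ is totally antisymmetric in its indices. With the standard orientation, $I=\int\psi_1\,d\psi_2\wedge d\psi_3=\frac{4\pi}3+O(\eta)$. By (17), the three nonlinear terms for $w-v$ equal
$$-I\big((\lambda_2-\lambda_3)\xi_2\xi_3,\ (\lambda_3-\lambda_1)\xi_1\xi_3,\ (\lambda_1-\lambda_2)\xi_1\xi_2\big).$$

Put $\tau=\frac{4\pi}3c_0\epsilon^2$. Taking $z=e_i$ in (21), and using (18) and (23), gives
$$
\begin{aligned}
\epsilon\xi_1+\tau\xi_2\xi_3&=r_1,\\
-\epsilon\xi_2+\tau\xi_1\xi_3&=r_2,\\
-2\tau\xi_1\xi_2&=\delta\|e_3\|_2^2+r_3,
\end{aligned}
\qquad\qquad|r_i|\le C\epsilon\,(\epsilon+\tau|\xi|)\,s.\tag{24}
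$$
Taking $z=w$, and using (22) and (23), gives
$$\epsilon(\xi_1^2-\xi_2^2)=\delta\|e_3\|_2^2\,\xi_3+O(\epsilon^2s|\xi|).\tag{25}$$

**Step 4: contradiction.** If $s=0$, the third equation of (24) gives $\delta=0$, which is false. So $s>0$.

The left sides of the first two equations form a vector of length $(\epsilon^2+\tau^2\xi_3^2)^{1/2}s$. Dividing by $s$ and absorbing small terms gives
$$\epsilon+\tau|\xi_3|\le C\epsilon\tau s .$$
Hence $\tau s\ge c$, $s\ge c\epsilon^{-2}$ and $|\xi_3|\le C\epsilon s$. With these bounds, the third equation of (24) and equation (25) give
$$|\xi_1\xi_2|\le C\epsilon s^2,\qquad|\xi_1^2-\xi_2^2|\le C\epsilon s^2.$$
Therefore
$$s^4=(\xi_1^2-\xi_2^2)^2+4\xi_1^2\xi_2^2\le C\epsilon^2s^4,$$
which is impossible for small $\epsilon$. ∎
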